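# A Tight Price of Anarchy for Simultaneous Vickrey Auctions with Subadditive Bidders

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the worst-case efficiency of simultaneous second-price auctions when bidders have independent subadditive valuations and obey the weak no-overbidding rule. We prove that every Bayes–Nash equilibrium attains at least one third of the optimal welfare, and that this is tight even with a single global bidder. The price of anarchy is therefore exactly 3, where the previous bounds were 2.061 and 4. Furthermore, we show that the strong no-overbidding rule has a strictly larger price of anarchy. We do not find its exact value, but we place it between 3.076 and 3.244.

## 1. Introduction

Many electronic markets sell related goods in separate auctions that close at the same time. A buyer in such a market cannot bid on bundles and must commit to one number per auction. The format is easy to run, but it can put goods in the wrong hands. In this paper we ask how large the resulting loss can be when each auction is a Vickrey auction and valuations are *subadditive*, meaning that no bundle is worth more than the sum of its parts.

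The loss is measured by the *price of anarchy*, the largest ratio of optimal welfare to equilibrium welfare. This ratio is unbounded unless overbidding is restricted, and two restrictions are standard. Under the *weak* rule, the expected sum of a bidder's winning bids may not exceed the expected value of what it wins. Under the *strong* rule, its bids on any bundle may not exceed that bundle's value. Feldman, Fu, Gravin and Lucier (2013) proved an upper bound of 4 for both rules and a lower bound of 2.061 for the weak rule. To our knowledge, this gap has not been narrowed since.

Our approach resembles that of Gerding, Dash, Byde and Jennings (2008). They study one *global bidder* facing a distribution of best competing bids. Their key step is to tie all the auctions together through a common value of a per-auction index. This reduces a bid vector to one parameter and to a high and a low level. We make a reduction of the same kind, but use it to bound the optimal utility instead of computing it. Our results are the following:

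- Under the weak rule, a global bidder can secure half of the surplus that any bundle offers at expected prices, however the prices are correlated (Theorem 1).
- Under the weak rule, the price of anarchy is exactly 3 (Theorem 3).
- Under the strong rule, it lies between $3+\frac1{13}$ and $3+\frac12(1-e^{-2/3})$ (Theorem 4). Thus the factor 4 is tight for neither rule, and the two rules have different worst cases.

Section 2 reviews earlier work and Section 3 gives the model. Section 4 analyses a global bidder under the weak rule, and Section 5 extends the analysis to the strong rule. Section 6 derives the efficiency results and Section 7 concludes. Three technical proofs are deferred to the appendix.

## 2. Related Work

Two strands of research meet here. The first takes the competition as given and optimises one agent's bids. Gerding et al. (2008) treat perfect substitutes with independent competing bids of distribution $G$. They show that the agent should enter every auction, and that optimal bids equalise the index $b(1-G(b))$ across auctions. They also show that a cap on the sum of bids can drive the agent into a single auction. Our lower bounds exploit a similar effect. Their study of efficiency is by simulation, and it covers neither subadditive valuations nor worst-case equilibria.

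The second strand bounds the inefficiency of equilibria. Christodoulou, Kovács and Schapira (2008) proved a bound of 2 for fractionally subadditive bidders. For subadditive bidders under the strong rule, Bhawalkar and Roughgarden (2011) proved a bound of 2 for pure equilibria with complete information. For Bayes–Nash equilibria they gave a logarithmic upper bound and a lower bound slightly above 2. Feldman et al. (2013) then obtained the bounds quoted above, together with a bound of 2 for first-price auctions. The latter is tight (Christodoulou, Kovács, Sgouritsa, & Tang, 2016). Later work adds a no-underbidding assumption (Feldman & Shabtai, 2021) or treats pay-your-bid auctions with budgets (Kroll, Schäfer, & Tsikiridis, 2026).

We borrow several devices from this literature. Bidding an independent sample of the prices, and discarding overpriced bundles from that sample, are both due to Feldman et al. (2013). Symmetry among three samples is used by Correa and Cristi (2023) for prophet inequalities. Randomised deviations that equalise a payoff are familiar from smoothness proofs (Syrgkanis & Tardos, 2013). The fact that a demanded bundle contains no overpriced subset is standard, as is the valuation in the proof of Theorem 3. Our proofs do not rely on any of the results cited.

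## 3. Bidding in Simultaneous Vickrey Auctions

### 3.1 The Auctions

There is a finite set $M$ of items, each sold in its own sealed-bid auction. The highest bid wins and pays the second-highest bid. Our upper bounds hold for any tie-breaking rule. For a vector $x$ and a set $S$ we write $x(S)=\sum_{j\in S}x_j$. For a number $x$ we write $x^+=\max(x,0)$ and $x^-=(-x)^+$.

### 3.2 The Bidders

Bidder $i$ has a private valuation $v_i$ that is monotone, has $v_i(\emptyset)=0$, and satisfies $v_i(X\cup Y)\le v_i(X)+v_i(Y)$. Valuations are independent across bidders, and $\mathbb E\,v_i(M)<\infty$. A bidder who wants just one item is *local*, and any other is *global*.

Fix a bidder with valuation $v$, and let the *price* $p_j$ be the best competing bid on item $j$. By independence, the distribution of $p$ does not depend on $v$. If a bid $b\in\mathbb R_{\ge0}^M$ wins the random set $W$, its utility is
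$$U(b)=\mathbb E[v(W)-p(W)].$$

**Definition 1.** *A bid $b$ is weakly permitted if $\mathbb E\,b(W)\le\mathbb E\,v(W)$. It is strongly permitted if $b(X)\le v(X)$ for every $X\subseteq M$.*

Every strongly permitted bid is weakly permitted. In an *equilibrium* under either rule, each bid that a bidder uses is permitted and maximises its utility among permitted bids.[^1] Mixed strategies are allowed.

[^1]: Deviations are subject to the rule, as in the earlier bounds above 2. If they were unrestricted, a bidder could buy any bundle at its expected price, and the argument of Section 6 would give a bound of 2.

## 4. A Global Bidder under the Weak Rule

This section proves the following guarantee.

**Theorem 1.** *Let $p$ be any non-negative random price vector with finite mean $\bar p$. If every weakly permitted bid has utility at most $u$, then $v(S)\le 2u+\bar p(S)$ for every $S\subseteq M$.*

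We may increase $u$ slightly so that it is positive, and then rescale so that $u=1$. Section 4.1 gives an inequality that holds for all bids, permitted or not. Section 4.2 selects the auctions to enter. Section 4.3 applies the inequality to three families of bids, and Section 4.4 combines the results.

### 4.1 The Bidder's Expected Utility

We measure everything relative to mean prices. Let $\xi_j=p_j-\bar p_j$ and $g(X)=v(X)-\bar p(X)$. Let $Q_j$ be the left-continuous quantile function of $\xi_j$. Let $t_j$ be the *rank* of $\xi_j$, with atoms split by independent randomisation. Thus $t_j$ is uniform on $[0,1]$ and $\xi_j=Q_j(t_j)$. The coordinates of $t$ may be dependent.

It is convenient to describe a bid by its winning probabilities $s\in[0,1]^M$. Define
$$W(s,t)=\{j:t_j\le s_j\},\qquad \eta(s)=-\sum_j\int_0^{s_j}Q_j,\qquad B(s)=\sum_j s_jQ_j(s_j),$$
where terms with $s_j=0$ are zero. Here $\eta(s)$ is the expected saving relative to mean prices. It is non-negative, because each $Q_j$ is non-decreasing and has integral zero. The quantity $B(s)$ is the expected excess of the winning bids over mean prices.

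**Lemma 1.** *For every $s$, we have $\mathbb E\,g(W(s,t))\le\max\{1-\eta(s),\,B(s)\}$.*

PROOF See Appendix A.1.

The first term covers permitted bids, whose utility is at most 1. The second covers forbidden bids, which on average win less value than their winning bids add up to.

### 4.2 Choosing the Auctions

Let $A\subseteq M$ maximise $g$, and put
$$\Gamma=g(A),\qquad N=\sum_{j\in A}\mathbb E\,\xi_j^+=\sum_{j\in A}\mathbb E\,\xi_j^-.$$
Theorem 1 asserts that $\Gamma\le2$.

**Lemma 2.** *The values of $g$ on the parts of any partition of $A$ sum to at least $\Gamma$. Moreover, $g(T)\ge0$ for all $T\subseteq A$, and $N\le1$.*

PROOF The first claim is subadditivity. It gives $g(T)\ge\Gamma-g(A\setminus T)\ge0$. Hence bidding $\bar p$ on $A$ and zero elsewhere is strongly permitted. This bid has utility at least $\sum_{j\in A}\mathbb E(\bar p_j-p_j)^+=N$, so $N\le1$. □

From now on $s_j=0$ outside $A$, and sums over $j$ run over $A$.

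### 4.3 Reducing the Bids to a Single Parameter

For each auction we use the index
$$H_j(s)=s\,Q_j(s)^+ .$$
It is non-decreasing and left-continuous, and it is strictly increasing where it is positive. We summarise a price vector by the single number $z=\sum_jH_j(t_j)$.

Let $t'$ and $t''$ be independent copies of the whole vector $t$. Primes mark the quantities derived from them. Define
$$N_\pm=\sum_j\mathbb E\min(\xi_j^\pm,\xi_j'^\pm).$$
Since $\mathbb E H_j(t_j)=\frac12\mathbb E\max(\xi_j^+,\xi_j'^+)$, we have
$$\mathbb Ez=N-N_+/2. \tag{1}$$

The first family consists of a high and a low bid. One multiplies every index of a sample by $\lambda$, and the other divides every index by $\lambda$. Let $c(x)=\min\{1,(x-1)^+\}$.

**Lemma 3.** *Suppose that $\Gamma>2$. For every $\lambda\ge1$,*
$$N\le\mathbb E\big[c(\lambda z)+z/\lambda\big], \tag{2}$$
$$\mathbb Ez\le\mathbb E\big[c(\lambda z)+(z/\lambda-1+N)^+\big]. \tag{3}$$
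*Inequality (3) is strict when $\lambda=1$.*

PROOF Let $W=\{j\in A:H_j(t_j)\le H_j(t_j')/\lambda\}$. We bound $\mathbb E\,g(W)$ from both sides.

First condition on $t$. Then $A\setminus W=\{j\in A:H_j(t'_j)<\lambda H_j(t_j)\}$ is almost surely of the form $W(s,t')$, with $B(s)\le\lambda z$. Lemma 1 bounds the conditional expectation of $g(A\setminus W)$ by $\max\{1,\lambda z\}$. By Lemma 2,
$$\mathbb E\,g(W)\ge\mathbb E\big(\Gamma-\max\{1,\lambda z\}\big)^+\ge1-\mathbb E\,c(\lambda z). \tag{4}$$
The last step is strict if $\lambda z\le2$ with positive probability. This is so for $\lambda=1$, because $\mathbb Ez\le1$.

Next condition on $t'$. Then $W=W(s,t)$, where $s_j$ is the largest number with $H_j(s_j)\le H_j(t'_j)/\lambda$. Thus $B(s)\le z'/\lambda$. The interval $[0,s_j]$ contains every rank at which $Q_j$ is negative. Therefore $\eta(s)=N-\rho$, where $\rho=\sum_j\int_0^{s_j}Q_j^+$. Lemma 1 gives
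$$\mathbb E\,g(W)\le\mathbb E\max\{1-N+\rho,\ z'/\lambda\}. \tag{5}$$

We have $\rho\le\sum_jH_j(s_j)\le z'/\lambda$ and $N\le1$. So the maximum in (5) is at most $1-N+z'/\lambda$. Together with (4), this proves (2).

The maximum is also at most $1-N+\rho+(z'/\lambda-1+N)^+$. If $H_j(s_j)>0$ then $s_j\le t'_j$, so
$$\mathbb E\rho\le\sum_j\mathbb E\int_0^{t_j'}Q_j^+=N_+/2 .$$
Together with (4) and (1), this proves (3). □

The second family bids the sample itself, including its entries below the mean.

**Lemma 4.** *If $\Gamma>2$, then $N_-<2\,\mathbb E(z-1)^+$.*

PROOF Take $s_j=t'_j$ on $A$, and let $y'=\sum_jt_j'Q_j(t_j')^-$. Then $B(s)=z'-y'$ and $\eta(s)\ge y'$. Also $\mathbb Ey'=N_-/2$. By symmetry, the set $W(s,t)$ and its complement in $A$ have the same distribution. Lemmas 1 and 2 therefore give
$$\Gamma\le2\,\mathbb E\big[\max\{1,z'\}-y'\big]=2+2\,\mathbb E(z-1)^+-N_- . \qquad\square$$

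The third family bids the lower of two samples in each auction.

**Lemma 5.** *Suppose that $N>0$, and let $\alpha=N_-/N$ and $\beta=N_+/N$. Then*
$$\Gamma\le3-N\,(3-3\alpha+\alpha^2-3\beta+2\beta^2).$$

PROOF Let $\psi(s)=\sum_j\big[H_j(s_j)-\int_0^{s_j}Q_j^-\big]$. We have $\psi\ge-\eta$, since $H_j(s_j)\ge\int_0^{s_j}Q_j^+$. We also have $1+\psi\ge B$, since $N\le1$. So the bound in Lemma 1 is at most $1+\psi(s)$.

Partition $A$ according to which of $t_j,t'_j,t''_j$ is smallest. The three parts have the same distribution, and the first is $W(s,t)$ with $s_j=\min(t'_j,t''_j)$. Hence
$$\Gamma\le3+3\,\mathbb E\psi(s)=3+\sum_j\mathbb E\operatorname{median}(\xi_j^+,\xi_j'^+,\xi_j''^+)-\sum_j\mathbb E\max(\xi_j^-,\xi_j'^-,\xi_j''^-).$$
Write $I_k^\pm=\sum_j\int_0^\infty\Pr(\xi_j^\pm>x)^k\,dx$. The first sum above equals $3I_2^+-2I_3^+$, and the second equals $3I_1^--3I_2^-+I_3^-$. Now $I_1^\pm=N$ and $I_2^\pm=N_\pm$, and the Cauchy–Schwarz inequality gives $I_3^\pm\ge N_\pm^2/N$. Substituting proves the lemma. □

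### 4.4 The Utility Guarantee

PROOF OF THEOREM 1 Suppose that $\Gamma>2$. We distinguish two cases.

**Case (1)** $N\le4/5$.

Average (3) over $\lambda=1,2,4,8$ with weights $w_\lambda=0.4,\ 0.24,\ 0.16,\ 0.2$. This gives $\mathbb Ez<\mathbb Ef(z)$, where
$$f(x)=\sum_\lambda w_\lambda\big[c(\lambda x)+(x/\lambda-\tfrac15)^+\big].$$
The function $f$ is convex between consecutive points of the following table, and it has slope $0.585$ beyond the last one.

| $x$ | $0$ | $1/4$ | $1/2$ | $1$ | $2$ |
|---|---|---|---|---|---|
| $f(x)$ | $0$ | $0.22$ | $0.492$ | $1$ | $1.97$ |

These values are exact. Hence $f(x)\le x$ for all $x\ge0$, which is a contradiction.

**Case (2)** $N>4/5$.

For $x\ge0$ we have $c(2x)+c(4x)+2(x-1)^+\le2x$. Indeed, the left side equals $(4x-1)^+$ for $x\le1/2$ and equals $2x$ afterwards. Add (2) for $\lambda=2$, (2) for $\lambda=4$, and Lemma 4. Using (1), we obtain
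$$2N+N_-<\tfrac{11}4\,\mathbb Ez=\tfrac{11}4(N-N_+/2).$$
That is, $\alpha+\frac{11}8\beta-\frac34<0$. Adding $9/5$ times this negative quantity to the bracket in Lemma 5 gives
$$3-3\alpha+\alpha^2-3\beta+2\beta^2>1.65+(\alpha^2-1.2\alpha)+(2\beta^2-0.525\beta).$$
The two quadratics are at least $-0.36$ and $-0.035$, so the right side exceeds $5/4$. Lemma 5 now gives $\Gamma<3-\frac45\cdot\frac54=2$, again a contradiction. □

## 5. Extension: The Strong Rule

Under the strong rule, one overpriced bundle is enough to forbid a bid, and the proof of Lemma 1 no longer applies. We again use a one-parameter family of high and low bids, but with a different index.

**Theorem 2.** *Let $\kappa=1+\frac12(1-e^{-2/3})$. If every strongly permitted bid has utility at most $u$, then $v(S)\le2u+\kappa\,\bar p(S)$ for every $S\subseteq M$.*

### 5.1 The Index

Add to each price independent noise that is uniform on $[\epsilon,2\epsilon]$. The bound $u$ remains valid, because the bidder can simulate the noise by lowering its bids, truncated at zero. Lowered bids remain permitted. We let $\epsilon\to0$ at the end, so we may assume that each price is at least $\epsilon$ and has a density.

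Consider one auction and drop its subscript. Let $G$ be the distribution function of $p$, and let $\pi(b)=\mathbb E[p\,\mathbf 1_{p\le b}]$ be the expected payment. Then $\pi(b)<b$ for $b>0$. Define
$$\Psi(b)=\exp\int_\epsilon^b\frac{dx}{x-\pi(x)},\qquad\Psi(0)=0.$$
This is a continuous increasing bijection of $[0,\infty)$. We need one estimate.

**Lemma 6.** $\displaystyle\int_0^\infty\frac{\pi(b)(1-G(b))}{b-\pi(b)}\,db\le\frac{\bar p}3.$

PROOF See Appendix A.2.

### 5.2 Withdrawing from Overpriced Bundles

PROOF OF THEOREM 2 For $0\le\tau<1$, let $\lambda(\tau)=2\tau$ if $\tau\le1/2$ and $\lambda(\tau)=1/(2-2\tau)$ otherwise. Then $\lambda(\tau)\lambda(1-\tau)=1$ for $\tau>0$. Given an independent sample $p'$ of the prices, define bids on $S$ by
$$\Psi_j(b_j(\tau))=\lambda(\tau)\,\Psi_j(p_j').$$
Let $X=\{j\in S:b_j(\tau)>p_j\}$, with $\tau$ uniform. Exchanging $(p,p',\tau)$ with $(p',p,1-\tau)$ almost surely replaces $X$ by $S\setminus X$. Hence $v(S)\le2\,\mathbb E\,v(X)$.

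These bids need not be permitted. Fix $p'$ and raise $\tau$ from zero, starting with all of $S$ active. Whenever a non-empty set of active items has total bid at least its value, withdraw that set. Let $\tau_j$ be the time at which item $j$ is withdrawn.

At any time the bids on the active items are strongly permitted. By subadditivity, the items withdrawn so far have value at most the sum of their bids at withdrawal. Therefore
$$\mathbb E[v(X)\mid p',\tau]\le u+\sum_{j\text{ active}}\pi_j(b_j(\tau))+\sum_{j\text{ withdrawn}}b_j(\tau_j).$$
After integrating over $\tau$, item $j$ contributes at most the supremum of
$$C_j(\tau)=(1-\tau)\,b_j(\tau)+\int_0^\tau\pi_j(b_j(x))\,dx .$$
This includes items that are never withdrawn.

Drop the subscript again. By the definition of $\Psi$,
$$\frac{dC}{d\tau}=(b-\pi(b))\Big[(1-\tau)\frac{d\ln\lambda}{d\tau}-1\Big].$$
This is positive for $0<\tau<1/2$ and zero for $\tau>1/2$. The supremum is therefore
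$$C(1/2)=\tfrac12p'+\tfrac12\,\mathbb E\big[p\,(1-\Psi(p)/\Psi(p'))^+\bigm|p'\big].$$
Put $Z=\ln(\Psi(p')/\Psi(p))$. By symmetry, $\mathbb E[p\,\mathbf 1_{p<p'}]\le\bar p/2$. By Fubini's theorem, $\mathbb E[pZ\,\mathbf 1_{p<p'}]$ is the integral in Lemma 6. The tangent at $Z=2/3$ gives
$$1-e^{-Z}\le\big(1-\tfrac53e^{-2/3}\big)+e^{-2/3}Z,$$
and both coefficients are positive. It follows that
$$2\,\mathbb E\,C(1/2)\le\bar p+\big(1-\tfrac53e^{-2/3}\big)\frac{\bar p}2+e^{-2/3}\,\frac{\bar p}3=\kappa\bar p .$$
Summing over $S$ completes the proof. □

## 6. Market Efficiency

Let $\mathrm{SW}$ be the expected total value of the equilibrium allocation, and let $\mathrm{OPT}$ be that of the best allocation.

**Definition 2.** *The price of anarchy under a rule is the supremum of $\mathrm{OPT}/\mathrm{SW}$ over all markets and all equilibria under that rule.*

In the examples below, ties between global and local bidders go to the global bidders. We write $[\,\cdot\,]$ for the indicator of a statement.

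**Theorem 3.** *Under the weak rule, the price of anarchy is exactly 3.*

PROOF *Upper bound.* Fix an equilibrium. Let $u_i(v_i)$ be the utility of bidder $i$ with valuation $v_i$, and let $q_j$ be the expected highest bid on item $j$. Every bidder faces mean prices of at most $q$. So Theorem 1 gives $v_i(S)\le2u_i(v_i)+q(S)$ for all $S$. Apply this to the bundles of an optimal allocation, sum over the bidders, and take expectations:
$$\mathrm{OPT}\le2\sum_i\mathbb E\,u_i(v_i)+q(M). \tag{6}$$
Payments are non-negative, so $\sum_i\mathbb E\,u_i(v_i)\le\mathrm{SW}$. The term $q(M)$ is the expected sum of the winning bids, so the rule gives $q(M)\le\mathrm{SW}$. In particular the mean prices are finite, as Theorem 1 requires. Hence $\mathrm{OPT}\le3\,\mathrm{SW}$.

*Lower bound.* Fix $0<h<1$. The items are a set $S$ of size $m\ge4/h^2$ and one further item $o$. There are four bidders.

- A global bidder has valuation $v(X)=[X\ne\emptyset]+[X\supseteq S]$, which is monotone and subadditive. It bids 1 on $o$ and zero elsewhere.
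- A local bidder values $o$ at 1 and bids zero.
- Two local *spoilers* each value one item of $S$ at $h$ and bid truthfully. Their items are independent and uniformly distributed.

All these bids are permitted, and no local bidder can improve. The global bidder has utility 1.

Suppose that the global bidder deviates, and bids at least $h$ on a fraction $\phi$ of $S$. It always wins at least $\phi m-2$ of those items. So the weak rule requires $(\phi m-2)h\le2$, which implies $\phi\le h$. It wins all of $S$ with probability at most $\phi^2$, and it pays at least $h\phi$ in expectation. Its utility is thus at most $1+\phi^2-h\phi\le1$.

The profile is therefore an equilibrium. It has $\mathrm{SW}\le1+2h$ and $\mathrm{OPT}\ge3$. Letting $h\to0$ completes the proof. □

The strong rule also counts losing bids, so it can act as a hard budget on a block of items. The next construction exploits this. It uses the idea, familiar from Colonel Blotto games, that uniformly distributed prices are hard to beat on a budget.

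Fix $0<\gamma<3/13$. For an integer $K$ and $1\le k\le K$, let $a_k=\sqrt{k/(\gamma K)}$ if $k\le\gamma K$, and let $a_k=1+1/K$ otherwise. As $K\to\infty$, both the average $\bar a$ of these numbers and the average of $\min(a_k,1/a_k)$ tend to $1-\gamma/3$. This limit exceeds $4\gamma$. So for large $K$ we have $\bar a<1$ and
$$\frac1K\sum_k\frac{\min(a_k,\theta)^2}{4a_k}\ \ge\ \frac{\theta^2}{4K}\sum_k\min(a_k,1/a_k)\ >\ \gamma\theta^2\qquad(0<\theta\le1). \tag{7}$$

A *block* has an odd number $n$ of items. In *state* $k$, its prices are the numbers $a_k(2\ell-1)/n^2$, for $1\le\ell\le n$, in uniformly random order. They sum to $a_k$.

**Lemma 7.** *Let the state be uniformly distributed. For all sufficiently large odd $n$, any bids on the block that sum to at most 1 win a majority of it with probability at most their expected payment.*

PROOF See Appendix A.3.

**Theorem 4.** *Under the strong rule, the price of anarchy is at least $3+\frac1{13}$ and at most $3+\frac12(1-e^{-2/3})$.*

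PROOF *Upper bound.* Using Theorem 2 in the derivation of (6) gives $\mathrm{OPT}\le(2+\kappa)\,\mathrm{SW}$.

*Lower bound.* There are two global bidders, $i=1,2$. For each we create a set $S_i$ of $m$ items, blocks $B_{i1},\dots,B_{iK}$, and an item $o_i$. Let $F_i$ consist of $o_i$ and all the blocks of the *other* bidder. Bidder $i$ has valuation $\sum_kv_{ik}$. Writing $Y=X\cap B_{ik}$, we set
$$v_{ik}(X)=\begin{cases}[Y\ne\emptyset]&\text{if }X\cap(S_i\cup F_i)=\emptyset,\\ 2+[Y=B_{ik}]&\text{if }X\supseteq S_i,\\ 1+[\,|Y|>n/2\,]&\text{otherwise.}\end{cases}$$

This function is monotone, and it is at least 1 on every set that meets $S_i\cup F_i\cup B_{ik}$. For subadditivity it therefore suffices to consider two such sets whose union contains $S_i\cup B_{ik}$. Either one of them contains $S_i$, or both meet $S_i$ and one holds a majority of the block. In both cases their values sum to at least 3.

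Bidder $i$ assigns the $K$ states to the other bidder's blocks by a uniformly random cyclic shift, and bids the corresponding prices there. It bids $K(1-\bar a)$ on $o_i$ and zero elsewhere. These bids sum to $K$, which is the value of every non-empty subset of $F_i$. So they are strongly permitted.

A local bidder values $o_i$ at $K(1-\bar a)$ and bids zero. Two spoilers of value $h$ bid on each $S_i$ as before, and we take $m\ge2K^2/h^2$. No local bidder can improve. Bidder $i$ wins $F_i$ for free and has utility $K$.

Consider a strongly permitted deviation by bidder $i$. It totals at most 1 on each $B_{ik}$ and at most $2K$ on $S_i$. So the fraction $\phi$ of $S_i$ with bids of at least $h$ satisfies $\phi\le2K/(hm)\le h/K$. For the set $W$ that it wins,
$$v_{ik}(W)\le1+[\,|W\cap B_{ik}|>n/2\,]+[W\supseteq S_i].$$
By Lemma 7, the payments on the blocks offset the middle terms in expectation. The utility is therefore at most $K+K\phi^2-h\phi\le K$, and the profile is an equilibrium.

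Here $\mathrm{SW}\le2K+4h$. Now give each global bidder its own $S_i$ and its own blocks, and give each $o_i$ to its local bidder. This yields welfare $2K(4-\bar a)$. Letting $K\to\infty$ and then $\gamma\to3/13$ gives the ratio $3+1/13$. □

## 7. Conclusions

We have shown that simultaneous Vickrey auctions with independent subadditive bidders have price of anarchy exactly 3 under the weak no-overbidding rule. The upper bound rests on a statement about one global bidder: it can always obtain half the surplus that is available at mean prices. The lower bound needs only one global bidder and three local ones.

For the strong rule we fall short of an exact answer. We have shown that its price of anarchy is strictly above 3 and lies between 3.076 and 3.244. We have no reason to think that either endpoint is tight, and closing this interval is the main question left open.

## Appendix A. Proofs

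### A.1 The Utility Inequality

**Lemma 1.** *For every $s$, we have $\mathbb E\,g(W(s,t))\le\max\{1-\eta(s),\,B(s)\}$.*

PROOF For a bid $b$, let $D(b)=\sum_j\mathbb E(b_j-p_j)^+$. This is continuous in $b$, and it equals $\mathbb E[b(W)-p(W)]$ however ties are broken. If $b$ is weakly permitted, then $U(b)\le1$. If not, then $\mathbb E\,v(W)<\mathbb E\,b(W)$, so $U(b)<D(b)$. Thus every bid satisfies
$$U(b)\le\max\{1,D(b)\}. \tag{8}$$

We may assume that $B(s)$ is finite. Put $b_j=\bar p_j+Q_j(s_j)$ if $s_j>0$, and $b_j=0$ otherwise. Then
$$D(b)=\sum_j\int_0^{s_j}\big(Q_j(s_j)-Q_j(x)\big)\,dx=B(s)+\eta(s).$$

The ranks are $t_j=G_j(p_j-)+\omega_j\big(G_j(p_j)-G_j(p_j-)\big)$. Here $G_j$ is the distribution function of $p_j$, and $\omega$ is uniform on $[0,1]^M$ and independent of $p$. Condition on $\omega$. The event $t_j\le s_j$ then agrees almost surely with either $p_j\le b_j$ or $p_j<b_j$.

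Bid $b_j+\epsilon$ in the first case and $(b_j-\epsilon)^+$ in the second. For almost every $p$ and all small enough $\epsilon$, this bid wins $W(s,t)$, possibly together with some items of price zero. Such items cannot lower the utility. By (8) and dominated convergence,
$$\mathbb E\big[v(W(s,t))-p(W(s,t))\bigm|\omega\big]\le\max\{1,\ B(s)+\eta(s)\}.$$
Averaged over $\omega$, the left side is $\mathbb E\,g(W(s,t))+\eta(s)$. □

### A.2 The Integral Estimate

**Lemma 6.** $\displaystyle\int_0^\infty\frac{\pi(b)(1-G(b))}{b-\pi(b)}\,db\le\frac{\bar p}3.$

PROOF Let $L(b)=\mathbb E\min(p,b)$, $\mu=L(b)/b$ and $r=\pi(b)/b$. Then $0\le r\le\mu\le1$ and $r<1$. Also $L'(b)=1-G(b)=\mu-r$. The function
$$V(b)=\tfrac13\big(L(b)-L(b)^4/b^3\big)$$
tends to $0$ as $b\to0$ and to $\bar p/3$ as $b\to\infty$. Its derivative is $\frac13[\mu-r+\mu^3(4r-\mu)]$, and the integrand is $r(\mu-r)/(1-r)$. It suffices to show that the integrand is at most $V'$. This is equivalent to
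$$R:=(\mu-r)(1-4r)+(1-r)\mu^3(4r-\mu)\ge0 .$$

Suppose first that $\mu\le1/4$. If $4r\ge\mu$, both terms are non-negative. Otherwise the first term is at least $9\mu/16$ and the second is at least $-\mu^4$.

Now suppose that $\mu\ge1/4$. Expanding gives
$$R=(1-\mu)\big[(1+\mu+\mu^2)(4r^2+\mu)-(1+\mu)(1+4\mu+\mu^2)\,r\big].$$
Since $4r^2+\mu\ge4r\sqrt\mu$, it is enough that
$$(1+\mu)(1+4\mu+\mu^2)\le4\sqrt\mu\,(1+\mu+\mu^2).$$
With $y=\sqrt\mu+1/\sqrt\mu$, this reads $(y-2)(y^2-2y-2)\le0$. It holds because $2\le y\le5/2$. □

### A.3 Bidding on a Block

**Lemma 7.** *Let the state be uniformly distributed. For all sufficiently large odd $n$, any bids on the block that sum to at most 1 win a majority of it with probability at most their expected payment.*

PROOF For bids $b$ that sum to at most 1, define
$$\phi_k=\frac1n\sum_j\min\Big\{1,\frac{nb_j}{2a_k}\Big\}\le\frac1{2a_k}.$$
As $a_k$ grows, $\phi_k$ does not increase and $a_k\phi_k$ does not decrease.

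In state $k$, the fraction of the block that is won has mean $\phi_k+O(1/n)$. It has variance $O(1/n)$, because the winning indicators of distinct items have covariance $O(1/n)$. The expected payment in this state is
$$\frac{a_k}n\sum_j\min\Big\{1,\frac{nb_j}{2a_k}\Big\}^2+O(1/n)\ \ge\ a_k\phi_k^2-O(1/n).$$
All these error terms are uniform in $b$.

Suppose that the claim fails along a sequence $n\to\infty$. Pass to a subsequence on which every $\phi_k$ converges. A violating bid wins a majority with positive probability in some state $k$. At least $n/4$ items of any majority have price at least $a_k/(2n)$, so $\phi_k\ge1/16$. The expected payments therefore stay bounded away from zero.

If all the limits of the $\phi_k$ are below $1/2$, the probability of a majority tends to zero by Chebyshev's inequality. This is a contradiction.

Otherwise, let $\theta$ be the largest $a_k$ for which $\lim\phi_k\ge1/2$. Then $\theta\le1$. The probability of a majority is at most
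$$\frac{|\{k:a_k\le\theta\}|}K+o(1)\le\gamma\theta^2+o(1).$$
By the two monotonicity properties, $a_k\lim\phi_k\ge\min(a_k,\theta)/2$ for every $k$. So the expected payment is at least the left side of (7), up to $o(1)$. This exceeds $\gamma\theta^2$, which is again a contradiction. □
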